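\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Head}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{On exponential decay and symmetry breaking for $O(N)$ models on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Polyakov's prediction on every graph of at most quadratic volume growth: for $N\ge3$, the spin correlations of the $O(N)$ model decay exponentially at all temperatures. The growth bound is only needed near infinity. We also show that the class of graphs on which a continuous symmetry is broken depends on $N$. There is an ergodic bond percolation on $\Z^3$, of density arbitrarily close to one, on which the rotor model is magnetized at low temperature, while for $N\ge3$ all Gibbs measures are rotation invariant at all temperatures.
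\end{abstract}

\section{Introduction}

A basic question about the $O(N)$ model on an infinite graph is whether it orders at low temperature. For $N\ge2$ the classical answers do not depend on $N$. The symmetry is never broken on a recurrent graph \cite{Ca,MW}, and it is broken on $\Z^d$ for $d\ge3$ \cite{FSS}. On a tree of bounded degree there is a phase transition exactly when the branching number exceeds one \cite{PS}. Burioni, Cassi and Vezzani \cite{BCV} proposed to classify all graphs by an averaged form of transience, again in the same way for every $N$.

The value of $N$ does affect the rate of decay in $\Z^2$. For the rotor model, $N=2$, correlations decay polynomially at low temperature \cite{FS}. For $N\ge3$, Polyakov \cite{Po} predicted exponential decay at all temperatures. This was recently proved by OpenAI \cite{OA} and by Ding, Huang and Yang \cite{DHY}; see also \cite{Sh}. These theorems concern the square lattice and, in \cite{OA}, its weighted subgraphs.

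Two questions remain. Does Polyakov's prediction hold on every two-dimensional graph, with no periodicity, planarity or coordinates? And can a graph break the symmetry for $N=2$ but not for $N=3$? In this paper we show that both answers are positive.

Graphs are simple and locally finite. We write $d$ for the graph distance and $B(x,r)$ for the closed ball. The constants $C$ and $c$ may change from line to line.

\subsection{Main results}

Let $G=(V,E)$ be a graph with couplings $0\le J_{uv}\le\beta$ on its edges. Each vertex carries a unit vector $S_x=(S^1_x,\ldots,S^N_x)$. For finite $\Lambda\subset V$, the $O(N)$ model in $\Lambda$ has density proportional to
\[
\exp\Big(\sum_{uv}J_{uv}\,S_u\cdot S_v\Big)
\]
with respect to the product of uniform measures. For the free measure $\av{\cdot}^0_\Lambda$ the sum is over the edges inside $\Lambda$. For the plus measure $\av{\cdot}^+_\Lambda$ it is over the edges meeting $\Lambda$, and the spins outside $\Lambda$ equal $(1,0,\ldots,0)$. Gibbs measures on $G$ are defined by the usual DLR equations. The model is {\em magnetized} at $x$ if $\inf_\Lambda\av{S^1_x}^+_\Lambda>0$.

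We call $G$ {\em asymptotically two-dimensional} if there is a constant $A$ such that, for every $r\ge1$,
\begin{equation}\label{eq:growth}
|B(x,r)|\le Ar^2\qquad\mbox{for all but finitely many }x.
\end{equation}
The exceptional set may depend on $r$. Such a graph may be transient.

\begin{Theorem}\label{thm:decay}
Let $G$ be connected and asymptotically two-dimensional. For all $N\ge3$ and $\beta<\infty$ there are $C,c>0$ such that, for all couplings in $[0,\beta]$, all finite $\Lambda$ and all $x,y\in\Lambda$,
\begin{equation}\label{eq:main}
\av{S_x\cdot S_y}^0_\Lambda\le Ce^{-c\,d(x,y)},
\qquad
\av{S^1_x}^+_\Lambda\le Ce^{-c\,d(x,V\setminus\Lambda)}.
\end{equation}
If $|B(x,r)|\le Ar^2$ for all $x$ and all $r\ge1$, then $C$ and $c$ depend only on $A$, $N$ and $\beta$.
\end{Theorem}

For the second result we take $J\equiv\beta$. Say that $G$ is {\em separating} if both of the following hold:
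\begin{itemize}
\item for $N=2$ and all large $\beta$, the model is magnetized at some vertex;
\item for all $N\ge3$ and all $\beta<\infty$, every Gibbs measure is $SO(N)$ invariant.
\end{itemize}

\begin{Theorem}\label{thm:sep}
{\rm(i)} There is a connected, asymptotically two-dimensional subgraph of $\Z^3$ which is separating.

{\rm(ii)} For every $\varepsilon>0$ there is a translation invariant ergodic bond percolation on $\Z^3$, with each edge open with probability at least $1-\varepsilon$, whose graph of open edges is almost surely separating.
\end{Theorem}

Thus no criterion for continuous symmetry breaking can be valid for all $N\ge2$, even among stationary subgraphs of $\Z^3$. We know of no earlier example of this. A related construction is due to Aru, Garban and Sep\'ulveda \cite{AGS}, who found environments in $\Z^2$ with mostly strong couplings in which the averaged rotor correlations decay exponentially.

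The upper bounds use an inequality from \cite{OA}, which is valid on any finite graph and is stated below. In \cite{OA} it is applied to Fourier modes of $\Z^2$. We construct test functions from random partitions instead, and use the fact that around each vertex the volume doubles at a bounded rate on most scales. The rest of this section collects the results we use. The proofs are in Section \ref{sec:proofs}, and Section \ref{sec:remarks} lists some consequences and questions.

\subsection{Background}

\Head{Local rotations}
For finite $\Omega$, let $\mathcal D_\Omega$ be the derivative along the simultaneous rotation of the spins of $\Omega$ in the first two coordinates. Thus $\mathcal D_\Omega S^2_x=S^1_x$ and $\mathcal D_\Omega S^1_x=-S^2_x$ for $x\in\Omega$. Put $j_{uv}=S^1_uS^2_v-S^2_uS^1_v$. Integration by parts gives, for smooth local $\Phi$,
\begin{equation}\label{eq:ward}
\av{\mathcal D_\Omega\Phi}=-\sum_{u\in\Omega,\ v\notin\Omega}J_{uv}\av{\Phi\,j_{uv}}.
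\end{equation}
This holds in any Gibbs measure, and in finite volume when $\Omega\subset\Lambda$. For the free measure we set $J=0$ on edges not inside $\Lambda$.

\Head{Correlation inequalities}
For $N=2$ write $S_x=e^{i\theta_x}$. By Ginibre's inequality \cite{Gi}, $\av{\cos\theta_x}$ and $\av{\cos(\theta_x-\theta_y)}$ are nonnegative and increase when couplings are raised, vertices are identified, or spins are pinned to $1$. By \cite{MMP}, if a set of spins is pinned to arbitrary values, then $|\av{e^{i\theta_x}}|$ is at most its value when they are all pinned to $1$.

The next statement combines inequalities of \cite{Du,KPV} with an argument of Aizenman and Simon \cite{AS}. We include the proof.

\begin{Proposition}\label{prop:corr}
Let $N\in\{2,3\}$. Then $\av{S^2_xS^2_y}^+_\Lambda\le\av{S^2_xS^2_y}^0_\Lambda$. Moreover, let $x\in\Omega\subset\Lambda$, and let $F=1$ or $F=S^1_y$ with $y\notin\Omega$. In both the free and the plus measure,
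\begin{equation}\label{eq:simon}
0\le\av{S^1_xF}\le\sum_{u\in\Omega,\ v\notin\Omega}J_{uv}\av{S^2_xS^2_u}\av{S^1_vF}.
\end{equation}
\end{Proposition}

\begin{proof}
Consider the model in $\Lambda$ with nonnegative fields in the first direction. This includes both measures. Condition on $r_u=|S^1_u|$ and put $\bar r_u=(1-r_u^2)^{1/2}$. The signs of $S^1$ form an Ising ferromagnet with couplings $J_{uv}r_ur_v$ and nonnegative fields. The directions of the remaining coordinates form an independent $O(N-1)$ model with couplings $J_{uv}\bar r_u\bar r_v$.

By the Griffiths and Ginibre inequalities, the logarithms of the two partition functions have nonnegative mixed derivatives in $r$ and in $\bar r$ respectively. Both are therefore supermodular in $r$, and the law of $r$ satisfies the FKG inequality. Let $\Psi$ be a product of first coordinates. The conditional expectation of $\Psi$ is nonnegative and increasing in $r$. That of $S^2_xS^2_y$ is nonnegative and decreasing. Hence $\av\Psi\ge0$ and
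\begin{equation}\label{eq:neg}
0\le\av{\Psi S^2_xS^2_y}\le\av{\Psi}\av{S^2_xS^2_y}.
\end{equation}
Taking $\Psi=S^1_u$ shows that $\av{S^2_xS^2_y}$ decreases in the fields, which is the first claim. Next, (\ref{eq:ward}) with $\Phi=S^2_xF$ gives
\[
\av{S^1_xF}=\sum_{u\in\Omega,\ v\notin\Omega}J_{uv}\big(\av{S^2_xS^2_u\,S^1_vF}-\av{S^2_xS^2_v\,S^1_uF}\big),
\]
and (\ref{eq:simon}) follows from (\ref{eq:neg}).
\end{proof}

\Head{The planar rotor}
We use the theorem of Fr\"ohlich and Spencer \cite[Theorem C]{FS} in the following form. For every $\eta>0$ there are $\beta\ge1$ and $c>0$ such that the infinite volume rotor model on $\Z^2$ satisfies
\begin{equation}\label{eq:FS}
\av{S_x\cdot S_y}_{\Z^2}\ge c\,(1+|x-y|)^{-\eta}.
\end{equation}
We only need $x-y$ parallel to an axis.

\Head{The rotation inequality}
Let $N=3$. Consider a finite graph with couplings in $[0,\beta]$, in which the spins on a set $P$ are pinned to arbitrary values. Orient each edge, and write $df(e)=f(z)-f(y)$ for $e=(y,z)$. Let $U_t$ be the rotation by the angle $t$ about the third axis. For a real function $h$ on the edges put
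\[
\mathcal R(h)=-\frac{d^2}{dt^2}\Big|_{t=0}\Big\langle\exp\sum_{e=(y,z)}J_e\,S_y\cdot(U_{th(e)}-I)S_z\Big\rangle .
\]
This is a quadratic form in $h$. The following is the fourth-order rotation inequality of \cite[Section 2]{OA}. Norms are taken with respect to counting measure.

\begin{Proposition}[\cite{OA}]\label{prop:OA}
Let $(f_a)$ be a finite family of complex functions on the vertices, vanishing on $P$. Put
\[
h(y,z)=\sum_a{\rm Im}\big(\overline{f_a(y)}f_a(z)\big),\qquad
T(e,e')=\sum_a df_a(e)\,\overline{df_a(e')}.
\]
Then
\[
\mathcal R(h)\le(6\beta^2+4\beta^{3/2}+\beta)\|T\|_\HS^2
+\beta\sum_{a,b}\min\big\{\|f_a\|_\infty^2\|df_b\|_2^2,\ \|f_b\|_\infty^2\|df_a\|_2^2\big\}.
\]
\end{Proposition}

As in \cite{OA}, larger $N$ are reduced to $N=3$ by conditioning on the coordinates $4,\ldots,N$ of all the spins. The directions of the first three coordinates then form an $O(3)$ model whose couplings still lie in $[0,\beta]$.

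\section{Decay and order}\label{sec:proofs}

\subsection{Lower bounds}

We begin with the rotor model. The first lemma transfers (\ref{eq:FS}) to a finite box.

\begin{Lemma}\label{lem:box}
There are $\beta_1$ and an integer $K_0\ge2$ such that the following holds for all large integers $\ell$. Let $\Lambda=[-\ell^{K_0},\ell^{K_0}]^2\cap\Z^2$, and let $x,y\in[-\ell,\ell]^2$ lie on a line parallel to an axis. Then for $N=2$ and $J\equiv\beta_1$,
\[
\av{S_x\cdot S_y}^0_\Lambda\ge\ell^{-1/40}.
\]
\end{Lemma}

\begin{proof}
Choose $\beta_1$ so that (\ref{eq:FS}) holds with $\eta=1/100$. By Ginibre's inequality and Proposition \ref{prop:corr},
\begin{align*}
c\,\ell^{-1/100}\le\av{\cos(\theta_x-\theta_y)}^+_\Lambda
&=2\av{S^2_xS^2_y}^+_\Lambda+\av{\cos(\theta_x+\theta_y)}^+_\Lambda\\
&\le\av{S_x\cdot S_y}^0_\Lambda+\av{\cos(\theta_x+\theta_y)}^+_\Lambda .
\end{align*}
We bound the last term by the complex shift of McBryan and Spencer \cite{MS}. Put $L=\ell^{K_0}$ and $\delta=1/(12\beta_1)$. Let $a(z)=\delta\log(L/\max\{|z|_\infty,\ell\})$ on $\Lambda$, and $a=0$ elsewhere. At most $12k$ edges join $\{|z|_\infty=k\}$ to $\{|z|_\infty=k+1\}$. Hence
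\[
\sum_e(\cosh da(e)-1)\le\sum_e da(e)^2\le12\delta^2\log(L/\ell).
\]
Shifting each $\theta_z$ to $\theta_z+ia(z)$ gives
\[
\av{\cos(\theta_x+\theta_y)}^+_\Lambda\le(L/\ell)^{-2\delta+12\beta_1\delta^2}=(\ell/L)^\delta .
\]
This is at most $1/\ell$ if $K_0\ge1+1/\delta$, and the lemma follows.
\end{proof}

From now on $K=5K_0$. For $i\in\{2,3\}$ and $|a|\le L$, let $Q_i(a,L)$ be the subgraph of $\Z^3$ induced by the square $\{x:x_i=a,\ |x|_\infty\le L\}$.

\begin{Lemma}\label{lem:order}
Let $G$ be a subgraph of $\Z^3$. Suppose that for every large power of two $m$, and for $i=2,3$, there are at least $m$ integers $a\in[m^2,4m^2)$ with $Q_i(a,m^K)\subset G$. Then there is a vertex at which the rotor model on $G$ is magnetized for all $\beta\ge2\beta_1$.
\end{Lemma}

\begin{proof}
We arrange some of the squares in a tree, and use the second moment method for trees as in \cite{EKPS}. Let $m_0$ be a large power of two and $m_{n+1}=m_n^2$. Put $M_0=1$ and $M_n=m_n$ for $n\ge1$. Generation $n$ consists of $M_n$ of the given squares $Q_i(a,m_n^K)$ with $a\in[m_n^2,4m_n^2)$, where $i=3$ for even $n$ and $i=2$ for odd $n$. Distribute the squares of generation $n+1$ equally, as children, among those of generation $n$.

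A parent and its child lie in planes $x_2=b$ and $x_3=a$, in some order. Call $(0,b,a)$ the {\em entrance} of the child and an {\em exit} of the parent. The entrance of the first square, which lies in a plane $x_3=a$, is $o=(0,0,a)$. In a square of generation $n$ the entrance and the exits lie on the line $x_1=0$, within distance $4m_n^4\le m_n^5$ of the center. By Lemma \ref{lem:box}, the free correlation in this square between the entrance and any exit is at least $m_n^{-1/8}$.

Form a graph $\mathcal T_n$ from disjoint copies of the squares of generations $0,\ldots,n-1$, by gluing each entrance to the corresponding exit. Its {\em leaves} are the $M_n$ exits of the last generation. Consider the free rotor model on $\mathcal T_n$ at $\beta_1$. The gluing points are cut vertices, so the angle differences in different squares are independent. The correlation of two vertices is therefore the product of the correlations in the squares between them.

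For a leaf $v$ let $\lambda_v=\av{e^{i(\theta_v-\theta_o)}}>0$. If the last square common to the routes from $o$ to the leaves $v$ and $w$ has generation $k$, then
\[
0\le\av{e^{i(\theta_v-\theta_w)}}\le\lambda_v\lambda_w\prod_{j\le k}m_j^{1/4}\le\lambda_v\lambda_w\,m_k^{1/2}.
\]
This includes $v=w$, with $k=n-1$. A fraction $1/M_k$ of the ordered pairs of leaves share a square of generation $k$. Hence $X=M_n^{-1}\sum_v\lambda_v^{-1}e^{i\theta_v}$ satisfies
\[
\av{Xe^{-i\theta_o}}=1,\qquad\av{|X|^2}\le\sum_{k\ge0}m_k^{1/2}/M_k=:C_0<\infty .
\]
Since $X$ depends only on the leaves, some values of the leaf spins give $e^{i\theta_o}$ a conditional mean of modulus at least $C_0^{-1/2}$. By \cite{MMP}, pinning all the leaves to $1$ gives $\av{\cos\theta_o}\ge C_0^{-1/2}$.

Now fix a finite set $\Lambda$ of vertices of $G$. Take $n$ so large that the natural map $\mathcal T_n\to G$ sends all leaves outside $\Lambda$. The squares lie in distinct planes, so each edge of $G$ has at most two preimages. Identify the vertices with the same image, raise the coupling of every edge of $G$ to $\beta\ge2\beta_1$, and pin all spins outside $\Lambda$. By Ginibre's inequality, $\av{S^1_o}^+_\Lambda\ge C_0^{-1/2}$.
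\end{proof}

\subsection{Bootstrap}\label{subsec:boot}

Call a vertex $x$ {\em $(A,L)$-flat} if $|B(y,r)|\le Ar^2$ for all $y\in B(x,L)$ and all $1\le r\le L$. In particular, the degrees in $B(x,L)$ are then at most $A$. Here we derive all the upper bounds from Theorem \ref{thm:annulus}, which is proved in the next two subsections.

Let $N=3$, and consider the graph induced by $B(x,4n)$. Let $Z(\sigma,\tau)$ be its partition function when the spins are pinned to $\sigma$ on $B(x,n)$ and to $\tau$ at distance $4n$ from $x$.

\begin{Theorem}\label{thm:annulus}
There is $C=C(A,\beta)$ such that if $n\ge2$ and $x$ is $(A,4n)$-flat, then for all $\sigma,\tau$ and all $g\in SO(3)$,
\[
Z(g\sigma,\tau)\ge\big(1-C(\log n)^{-1/3}\big)Z(\sigma,\tau).
\]
\end{Theorem}

Let $SO(3)$ act on the first three coordinates of all the spins simultaneously. A bounded function $\varphi$ is {\em centered} if $\int\varphi(gS)\,dg=0$ for every $S$. Both $S^2_x$ and $j_{uv}$ are centered. Let $\mathcal F_{x,L}$ be the $\sigma$-field of the spins at distance at least $L$ from $x$. The iteration over nested annuli in the next proof is classical; see for example \cite{ISV}.

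\begin{Lemma}\label{lem:local}
Let $N\ge3$ and $q>0$. Suppose that $x$ is $(A,L)$-flat and that $\varphi$ is a centered function of the spins in $B(x,1)$. Then, for every boundary condition,
\[
\big|\E[\varphi\mid\mathcal F_{x,L}]\big|\le C(A,\beta,q)\,L^{-q}\,\|\varphi\|_\infty .
\]
\end{Lemma}

\begin{proof}
By conditioning we may assume that $N=3$. For $k\ge1$ let $\varphi_k=\E[\varphi\mid\mathcal F_{x,4^k}]$. This is a function of the spins at distance exactly $4^k$ from $x$. It is centered, since the conditional law commutes with rotations.

Let $n=4^k$ with $4n\le L$, and let $\varepsilon=C(\log n)^{-1/3}$ be as in Theorem \ref{thm:annulus}. We have
\[
\varphi_{k+1}(\tau)=\frac{\int\varphi_k(\sigma)Z(\sigma,\tau)\,d\sigma}{\int Z(\sigma,\tau)\,d\sigma}.
\]
The function $Z_*(\sigma)=\max_gZ(g\sigma,\tau)$ is rotation invariant, so $\int\varphi_kZ_*\,d\sigma=0$. Also $(1-\varepsilon)Z_*\le Z\le Z_*$. Hence $\|\varphi_{k+1}\|_\infty\le2\varepsilon\|\varphi_k\|_\infty$ if $\varepsilon\le1/2$, and the same bound is trivial otherwise. It follows that
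\[
\|\varphi_{k+1}\|_\infty\le C^k(k!)^{-1/3}\|\varphi\|_\infty ,
\]
which decays faster than any power of $4^k$. Take the largest allowed $k$ and use the tower property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Since $\av{S_x\cdot S_y}^0_\Lambda=N\av{S^1_xS^1_y}^0_\Lambda$, conditioning reduces both bounds to $N=3$.

We start with the free measure. Setting $J=0$ off $\Lambda$, we may enlarge $\Lambda$ at will. Let $z$ be $(A,L)$-flat with $d(z,y)>L$, and apply (\ref{eq:simon}) with $\Omega=B(z,L)$ and $F=S^1_y$. There are at most $A^2L^2$ terms. In each of them $d(z,u)=L$, so $\av{S^2_zS^2_u}\le CL^{-3}$ by Lemma \ref{lem:local}. We can therefore fix $L=L(A,\beta)$ so that, for all such $z$,
\[
\av{S^1_zS^1_y}\le\tfrac12\max_{v\in B(z,L+1)}\av{S^1_vS^1_y}.
\]
By (\ref{eq:growth}), the set $W$ of vertices which are not $(A,L)$-flat is finite. If $d(x,W\cup\{y\})\ge t$, iteration gives $\av{S^1_xS^1_y}\le2^{-\lfloor t/(L+1)\rfloor}$. One of $x$ and $y$ is at distance at least $(d(x,y)-{\rm diam}\,W)/2$ from $W$. By symmetry, this proves the first bound in (\ref{eq:main}).

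For the plus measure, apply (\ref{eq:simon}) with $\Omega=\Lambda$ and $F=1$, and then the first claim of Proposition \ref{prop:corr}. The degrees of $G$ are bounded, so
\begin{equation}\label{eq:sum}
\av{S^1_x}^+_\Lambda\le\sum_{u\in\Lambda,\ v\notin\Lambda}J_{uv}\av{S^2_xS^2_u}^0_\Lambda
\le C\sum_{u:\ d(x,u)\ge d(x,V\setminus\Lambda)-1}e^{-c\,d(x,u)}.
\end{equation}
It remains to see that balls grow subexponentially, uniformly in the center. Fix an integer $s$, and let $W_s$ be the finite set of vertices with $|B(z,s)|>As^2$. A vertex of $B(x,r)\setminus W_s$ is joined to $x$, or to a neighbor of $W_s$, by a path of length at most $r$ avoiding $W_s$. Cutting the path into pieces of length $s$ gives $|B(x,r)|\le C_s(As^2)^{\lceil r/s\rceil}$. For large $s$ this is at most $C'e^{cr/2}$, and (\ref{eq:sum}) gives the second bound.

If the growth bound holds at all vertices, then $W$ and $W_s$ are empty, and the constants depend only on $A$, $N$ and $\beta$.
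\end{proof}

The next lemma needs flatness only near a sequence of cuts. Write $\partial\Lambda$ for the set of vertices of $\Lambda$ with a neighbor outside $\Lambda$.

\begin{Lemma}\label{lem:inv}
Suppose there are constants $A,q$, finite sets $\Lambda_j$ and integers $L_j\to\infty$ such that, for large $j$, all vertices of $\partial\Lambda_j$ are $(A,L_j)$-flat and $|\partial\Lambda_j|\le L_j^q$. Suppose also that each fixed vertex lies in $\Lambda_j$, at distance at least $L_j$ from $\partial\Lambda_j$, for all large $j$. Then for all $N\ge3$ and $\beta<\infty$, every Gibbs measure is $SO(N)$ invariant.
\end{Lemma}

\begin{proof}
Let $\Phi$ be smooth and local, and let $\mathcal D\Phi$ be its derivative along the global rotation in the first two coordinates. For large $j$ we have $\mathcal D\Phi=\mathcal D_{\Lambda_j}\Phi$, and $\Phi$ is $\mathcal F_{u,L_j}$ measurable for every $u\in\partial\Lambda_j$. Apply (\ref{eq:ward}), and then Lemma \ref{lem:local} to each $j_{uv}$ with exponent $q+1$. This gives
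\[
|\av{\mathcal D\Phi}|\le\beta A\,L_j^q\cdot CL_j^{-q-1}\|\Phi\|_\infty\longrightarrow0 .
\]
So $\av{\mathcal D\Phi}=0$ for all such $\Phi$, and the measure is invariant under rotations of the first two coordinates. The same holds for any pair of coordinates, and these rotations generate $SO(N)$.
\end{proof}

\subsection{Partitions of an annulus}\label{subsec:part}

In this subsection and the next, $x$ is $(A,4n)$-flat and constants depend only on $A$ and $\beta$. We may assume that $n$ is large, since for bounded $n$ Theorem \ref{thm:annulus} holds by increasing $C$. We work in the graph induced by $B(x,4n)$, which has at most $Cn^2$ edges. Distances are still those of $G$. The pinned set is $P=B(x,n)\cup\{y:d(x,y)=4n\}$. Put
\[
\rho(y)=\min\{\max\{d(x,y),2n\},3n\}.
\]
Then $d\rho$ takes values in $\{0,\pm1\}$. Let $E_0$ be its support. The endpoints of edges of $E_0$ are at distance between $2n$ and $3n$ from $x$. Finally, let
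\[
\kappa=\lfloor\tfrac12\log_2n\rfloor,\qquad D=\lceil\kappa^{1/3}\rceil .
\]
For large $n$ we have $D\ge16$ and $D2^\kappa\le n$.

A family of functions is {\em separated} if no edge meets the supports of two different members.

\begin{Lemma}\label{lem:part}
For each $1\le j\le\kappa$ there is a separated family $\mathcal X_j$ of functions $\chi:B(x,4n)\to[0,1]$, vanishing on $P$, with the following properties. Each $\chi\in\mathcal X_j$ satisfies $|d\chi|\le2^{-j}$, and its support meets at most $CD^24^j$ edges. Moreover, the function
\[
w(y,z)=\frac1\kappa\sum_{j=1}^\kappa\sum_{\chi\in\mathcal X_j}\chi(y)\chi(z)
\]
on the edges takes values in $[0,1]$ and satisfies
\begin{equation}\label{eq:loss}
\sum_{e\in E_0}(1-w(e))\le Cn^2/D .
\end{equation}
\end{Lemma}

\begin{proof}
We use the random partitions of Calinescu, Karloff and Rabani \cite{CKR}, with the local estimate and the sum over scales of \cite{FRT,MN}. Fix $j$ and put $\ell=2^j$. Choose $r$ uniformly in $[D\ell/4,D\ell/2]$, and independently order $B(x,4n)$ uniformly at random. Assign each vertex to the first vertex within distance $r$ of it. This partitions $B(x,4n)$ into cells, each of size at most $A(D\ell)^2$.

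Let $y$ be an endpoint of an edge of $E_0$, so that $B(y,D\ell)\subset B(x,4n)$. Call $y$ {\em padded} if $B(y,2\ell)$ lies in one cell. This happens whenever the first vertex of $B(y,r+2\ell)$ belongs to $B(y,r-2\ell)$. Put $\gamma(s)=\log|B(y,s)|$. Given $r$, the probability that $y$ is not padded is at most
\[
1-\frac{|B(y,r-2\ell)|}{|B(y,r+2\ell)|}\le\gamma(r+2\ell)-\gamma(r-2\ell).
\]
Since $\gamma$ is nondecreasing and $2\ell\le D\ell/8$, the average over $r$ is at most
\[
\frac{16}{D}\big(\gamma(D2^j)-\gamma(D2^{j-3})\big).
\]
Summing over $j$, the expected number of scales at which $y$ is not padded is at most
\begin{equation}\label{eq:tele}
\frac{48}{D}\,\gamma(D2^\kappa)\le\frac{48}{D}\log(An^2)\le\frac{C\kappa}{D}.
\end{equation}

For a cell at scale $j$ whose set $Y$ of padded vertices is nonempty, put $\chi(z)=\max\{0,1-d(z,Y)/\ell\}$. Let $\mathcal X_j$ be the family of these functions. The support of $\chi$ and all its neighbors lie in the cell. So the family is separated, the bound on the number of edges holds, and $0\le w\le1$. Also $\chi$ vanishes on $P$, because $\ell\le n$.

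If both endpoints of $(y,z)\in E_0$ are padded at scale $j$, then they lie in the same cell and $\sum_{\chi\in\mathcal X_j}\chi(y)\chi(z)=1$. By (\ref{eq:tele}), the bound (\ref{eq:loss}) holds in expectation. It therefore holds for some choice of the partitions.
\end{proof}

\subsection{Upper bound on the cost of a rotation}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
We will show that, for all values of the pinned spins,
\begin{equation}\label{eq:goal}
\mathcal R(d\rho)\le Cn^2\kappa^{-1/3}.
\end{equation}
This implies the theorem, by the following argument from \cite{OA}. After a global rotation we may assume that $g$ is a rotation about the third axis. Put $Z(t)=Z(U_t\sigma,\tau)$. The function $u=(3n-\rho)/n$ equals $1$ on $B(x,n)$ and $0$ at distance $4n$. Changing variables from $S_y$ to $U_{su(y)}S_y$ shows that, with pinned values $(U_t\sigma,\tau)$,
\[
-Z''(t)/Z(t)=\mathcal R(du)=n^{-2}\mathcal R(d\rho)\le C\kappa^{-1/3}.
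\]
Since $Z$ is positive and $2\pi$-periodic, integrating twice from a maximum gives $\min Z\ge(1-C\kappa^{-1/3})\max Z$, as required.

To prove (\ref{eq:goal}) we construct a family for Proposition \ref{prop:OA} with $h=d\rho$ exactly. It is a union of separated groups of two kinds.

\Head{Wave groups}
For $1\le j\le\kappa$ and $\ell=2^j$, group $j$ consists of the functions
\[
f=\big(\kappa\sin(1/\ell)\big)^{-1/2}\,\chi\,e^{i\rho/\ell},\qquad\chi\in\mathcal X_j .
\]
Because $d\rho\in\{0,\pm1\}$, we have ${\rm Im}(\overline{f(y)}f(z))=\kappa^{-1}\chi(y)\chi(z)\,d\rho(y,z)$. So these groups together contribute $w\,d\rho$ to $h$. Using $\sin(1/\ell)\ge1/(2\ell)$, we get
\begin{equation}\label{eq:wave}
\|f\|_\infty^2\le\frac{2\ell}{\kappa},\qquad\|df\|_\infty^2\le\frac{8}{\kappa\ell}.
\end{equation}

\Head{Edge groups}
The remainder $b=(1-w)\,d\rho$ satisfies $|b|\le1$ and $\sum_e|b(e)|\le Cn^2/D$. For each edge $e=(y,z)$ with $b(e)\ne0$, take
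\[
f_e=|b(e)|^{1/2}\big({\bf 1}_y+i\,{\rm sgn}(b(e))\,{\bf 1}_z\big).
\]
This function vanishes on $P$. It contributes $b(e)$ to $h(e)$ and nothing on other edges. Also $\|f_e\|_\infty\le1$ and $\|df_e\|_2^2\le C|b(e)|$. The degrees are at most $A$, so a greedy coloring divides these functions into at most $C$ separated groups. With them included, $h=d\rho$.

\Head{The Hilbert--Schmidt term}
Let $T_g$ be the contribution of a group $g$ to $T$. In an edge group the gradients have disjoint supports, so
\[
\|T_g\|_\HS^2=\sum_{f_e\in g}\|df_e\|_2^4\le Cn^2/D .
\]
Now take wave groups $j\le k$. For $f$ in group $j$ and $f'$ in group $k$, let $\nu(f,f')$ be the number of edges meeting both supports. Then $\nu(f,f')\le CD^24^j$. Since both groups are separated, $\sum_{f,f'}\nu(f,f')\le Cn^2$. By (\ref{eq:wave}),
\[
{\rm tr}(T_jT_k)=\sum_{f,f'}\Big|\sum_e df(e)\overline{df'(e)}\Big|^2
\le\frac{64}{\kappa^22^{j+k}}\sum_{f,f'}\nu(f,f')^2
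\le\frac{CD^2n^2}{\kappa^2}\,2^{j-k}.
\]
Summing over $j$ and $k$, and adding the edge groups by the triangle inequality,
\begin{equation}\label{eq:HS}
\|T\|_\HS^2\le Cn^2\Big(\frac{D^2}{\kappa}+\frac1D\Big).
\end{equation}

\Head{The sum over pairs}
For a nonempty group $g=\{f_1,\ldots,f_m\}$ put
\[
s_g=\max_a\|f_a\|_\infty^2,\qquad\mathcal E_g=\sum_a\|df_a\|_2^2 .
\]
Before applying Proposition \ref{prop:OA}, replace the group by the functions
\[
\tilde f_p=m^{-1/2}\sum_{a=1}^me^{2\pi ipa/m}f_a,\qquad p=1,\ldots,m .
\]
This is a unitary transformation, so it does not change $h$, $T$ or $\mathcal E_g$. The supports of the $f_a$ are disjoint, so $\sum_p\|\tilde f_p\|_\infty^2=s_g$. The sum over pairs in Proposition \ref{prop:OA} is then at most
\begin{equation}\label{eq:pairs}
\sum_{g,g'}\min\{s_g\mathcal E_{g'},\ s_{g'}\mathcal E_g\}.
\end{equation}
For wave group $j$, (\ref{eq:wave}) gives $s_j\le2^{j+1}/\kappa$ and $\mathcal E_j\le Cn^22^{-j}/\kappa$. A pair of wave groups thus contributes at most $Cn^22^{-|j-k|}/\kappa^2$, and all such pairs contribute at most $Cn^2/\kappa$. There are boundedly many edge groups, each with $s_g\le1$ and $\mathcal E_g\le Cn^2/D$. The pairs containing one of them contribute at most $C\sum_{g'}\mathcal E_{g'}\le Cn^2(1/\kappa+1/D)$.

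Combining these bounds on (\ref{eq:pairs}) with (\ref{eq:HS}), we obtain $\mathcal R(d\rho)\le Cn^2(D^2/\kappa+1/D)$. By the choice of $D$, this is (\ref{eq:goal}).
\end{proof}

\subsection{Separating graphs}

It remains to construct graphs to which both Lemma \ref{lem:order} and Lemma \ref{lem:inv} apply.

\begin{proof}[Proof of Theorem \ref{thm:sep}(i)]
Let
\[
G=\bigcup_{k\ge2}\big(Q_2(k^2,k^K)\cup Q_3(k^2,k^K)\big).
\]
The square $Q_2(k^2,k^K)$ meets the $Q_3$ squares with indices $k$ and $k+1$, so $G$ is connected. The indices $m\le k<2m$ give the squares required by Lemma \ref{lem:order}.

Let $y$ be a vertex with $|y|_\infty=R$, and let $1\le r\le(R/2)^{1/K}$. Every square meeting the cube $y+[-r,r]^3$ has $k^K\ge R/2$, and hence $k\ge r$. The corresponding numbers $k^2$ differ by more than $2r$. So at most two squares meet the cube, and
\[
|B(y,r)|\le2(2r+1)^2\le18r^2 .
\]
Thus $G$ is asymptotically two-dimensional. Finally, let $\Lambda_j$ be the set of vertices in $[-j,j]^3$, and let $L_j=\lfloor(j/4)^{1/K}\rfloor$. The vertices of $\partial\Lambda_j$ are $(18,L_j)$-flat, and there are at most $Cj^2$ of them. Lemma \ref{lem:inv} applies with $q=3K$.
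\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}(ii)]
Let $\xi_1,\xi_2,\xi_3$ be independent uniform $2$-adic integers, and put $p=K+1$. A {\em $j$-plane} is a plane $\{x_i=a\}$ with $a+\xi_i\equiv0\pmod{2^j}$. The {\em $j$-wall} is the set of vertices within distance $2^j$, in $\Z^3$, of a $pj$-plane. Fix $j_0$. An edge is closed if, for some $j\ge j_0$, it has an endpoint in the $j$-wall and lies in no $j$-plane. Let $G$ be the graph of open edges.

The configuration is a factor of the action $\xi\mapsto\xi+x$ of $\Z^3$, which is ergodic. A given edge is closed with probability at most $18\sum_{j\ge j_0}2^{(1-p)j}$. This is less than $\varepsilon$ for large $j_0$.

The probability that some $pj$-plane comes within distance $2^{Kj+1}$ of the origin is at most $15\cdot2^{-j}$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:BC}
\mbox{for all large $j$, no $pj$-plane is within distance $2^{Kj+1}$ of the origin.}
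\end{equation}
We show that (\ref{eq:BC}) implies that $G$ is separating.

Let $m=2^j$ with $j$ large. For each $i$ there are $3m$ values $a\in[m^2,4m^2)$ for which $\{x_i=a\}$ is a $j$-plane. Such a plane is also a $j'$-plane for every $j'\le j$, so its edges are not closed at those levels. By (\ref{eq:BC}), the cube $[-m^K,m^K]^3$ meets no $j'$-wall with $j'>j$. Hence $Q_i(a,m^K)\subset G$, and Lemma \ref{lem:order} applies.

Next, the $pj$-planes divide $\Z^3$ into half-open cubes of side $2^{pj}$. Let $\Lambda_j$ be the cube containing the origin, and put $L_j=2^{j-2}$. Every $u\in\partial\Lambda_j$ is within distance $1$ of a $pj$-plane. If $y\in B(u,L_j)$ and $1\le r\le L_j$, then $B(y,r)$ lies in the $j$-wall, where all open edges lie in $j$-planes. The cube $y+[-r,r]^3$ meets at most three $j$-planes, so $|B(y,r)|\le27r^2$. Thus $u$ is $(27,L_j)$-flat.

For large $j$ we also have $|\partial\Lambda_j|\le6\cdot4^{pj}\le L_j^{3p}$. By (\ref{eq:BC}), each fixed vertex eventually lies in $\Lambda_j$, at distance at least $L_j$ from $\partial\Lambda_j$. So Lemma \ref{lem:inv} applies.
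\end{proof}

\section{Further remarks}\label{sec:remarks}

\subsection{Examples}

Theorem \ref{thm:decay} gives exponential decay at all temperatures, for $N\ge3$, in each of the following cases.
\begin{enumerate}
\item The triangular and hexagonal lattices, Penrose tilings, and slabs $\Z^2\times\{1,\ldots,k\}$ of any thickness.
\item Any ferromagnetic pair interaction on $\Z^2$ of bounded range and strength. No periodicity is needed.
\item Any recurrent Cayley graph, since such a graph has at most quadratic growth by Varopoulos' theorem.
\item The graph of Theorem \ref{thm:sep}(i). It is transient by \cite{Ca,MW}, because the rotor model orders on it.
\end{enumerate}

\subsection{Final comments}

\begin{enumerate}
\item We have proved decay of the spin correlations and, on the graphs of Theorem \ref{thm:sep}, rotation invariance of all Gibbs measures. We have not proved that the Gibbs measure is unique. Is it unique on every asymptotically two-dimensional graph when $N\ge3$?
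\item A graph with $|B(x,r)|\le Ar^2\log(r+1)$ for all $x$ and $r$ is still recurrent. Does Theorem \ref{thm:decay} hold for such graphs? The gain in Theorem \ref{thm:annulus} is too small to decide this.
\item Is there a graph on which the $O(3)$ model is magnetized at low temperature, but the $O(4)$ model is not magnetized at any temperature?
\end{enumerate}

\end{document}
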